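# The Gaussian conjecture for asymptotic Betti numbers fails in every dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein, Erman and Lazarsfeld conjectured that each row of the Betti table of a very positive embedding of a smooth projective variety is asymptotically Gaussian. We show that the conjecture fails for the first and the $n$-th row of every smooth complex projective variety of dimension $n\ge2$. For surfaces we determine the leading asymptotics of both rows. For threefolds we prove that the conjecture does hold for the middle row.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n$. Let $L=L_d=dA+P$, with $A$ ample, $P$ arbitrary and $d\gg0$. Put $r=h^0(L)-1\asymp d^n$. Let $k_{p,q}=\dim K_{p,q}(X;L)$ be the number of minimal $p$-th syzygies of degree $p+q$ of the coordinate ring of $X\subset\mathbb P^r$.

**Conjecture** ([EEL, Conjecture B], [EL2, Conjecture 3.2]). For each $1\le q\le n$ there is a function $F_q(d)$ such that
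$$F_q(d)\,k_{p_d,q}\to \exp(-a^2/2)\qquad\text{whenever}\quad (2p_d-r)/\sqrt r\to a .$$

**Previous results.** Ein and Lazarsfeld [EL1] proved that, for $1\le q\le n$,
$$k_{p,q}\neq0\quad\text{if}\quad C_1d^{q-1}\le p\le r-C_2d^{n-1}.\tag{1}$$
Park [Pa] later sharpened this range. Much less is known about the size of $k_{p,q}$.

- The conjecture holds for curves [EEL]. Analogues hold for random Betti tables [EEL] and random flag complexes [EY]. Numerical data for $\mathbb P^2$ appear in [BEGY].
- Bruce [Br] treated the bundles $\mathcal O(d,2)$ on Hirzebruch surfaces, where the first row is Gaussian and the second is not. These bundles grow in a non-ample direction, so the conjecture does not cover them.
- Erman [Er] estimated the column sums $\sum_qk_{p,q}$ up to a factor polynomial in $r$. His bounds do not separate the rows.

To my knowledge, the conjecture had not been decided for any variety of dimension at least two. The asymptotics for $\mathbb P^2$ are singled out as an open problem in [EEL].

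**New results.**

**Theorem A.** *For all $X,A,P$ with $n\ge2$, the conjecture is false for $q=1$ and for $q=n$. For $n=3$ and $q=2$ it is true.*

This follows from two more precise statements. Write $x_+=\max(x,0)$.

**Theorem B.** *Let $n=2$. Uniformly for $t=p/r$ in a compact subset of $(0,1)$,*
$$k_{p,1}=\binom rp\Big(r(1-t)(1-2t)_++O(\sqrt r)\Big),\qquad 
k_{p,2}=\binom rp\Big(r\,\frac{(1-t)^2}{t}(2t-1)_++O(\sqrt r)\Big).$$

**Theorem C.** *Let $n\ge3$. There are $c,C>0$ such that the following hold for $d\gg0$.*

1. *For $q\in\{1,n\}$ we have $2^{r-Cd^{n-1}}\le\sum_pk_{p,q}\le2^{r-cd^{n-1}}$.*
2. *We have $k_{p+1,1}\le(1-c/d)\,k_{p,1}$ for $p\ge r/2-cd^{n-1}$, and $k_{p-1,n}\le(1-c/d)\,k_{p,n}$ for $p\le r/2+cd^{n-1}$.*
3. *If $n=3$ and $p=r/2+O(\sqrt r)$, then $k_{p,2}=(1+o(1))\,\frac r4\binom rp$.*

Thus every case in dimensions two and three is decided. We do not decide the rows $1<q<n$ for $n\ge4$.

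**Method.** The starting point is the work of Conca, Juhnke-Kubitzke and Welker [CJW] on subdivisions of simplicial complexes. These include edgewise subdivisions, which give Gröbner degenerations of Veronese rings. They write Betti numbers as sums over vertex subsets by Hochster's formula. They then isolate a small piece of the subdivision and let the other vertices vary freely. This gives nonvanishing.

We use the same idea to get upper bounds for $X$ itself. Lemma 1 replaces Hochster's formula by an inequality summed over subsets of a set of points. Lemma 2 cuts off one layer of a subdivision. Property (Z3) below lets the remaining variables vary freely. Finally, the Kruskal–Katona theorem converts a bound on the sum of a row into a statement about its shape.

## 2. Counting Koszul cycles

Let $U,V,W$ be finite-dimensional spaces of sections of line bundles on an irreducible variety $Y$. The Koszul differential on $U\otimes\bigwedge V$ is
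$$\partial_V(u\otimes v_1\wedge\dots\wedge v_p)=\sum_i(-1)^{i-1}uv_i\otimes v_1\wedge\cdots\widehat{v_i}\cdots\wedge v_p .$$
Let $Z(U;V,W)\subset U\otimes\bigwedge V\otimes\bigwedge W$ be the common kernel of $\partial_V$ and $\partial_W$, in all exterior degrees. Put
$$\zeta(U;V,W)=2^{-\dim V-\dim W}\dim Z(U;V,W).$$
We omit $W$ when it is zero. The number $\zeta$ is symmetric in $V,W$ and has the following properties.

- **(Z1)** It is unchanged by pullback under a dominant map, and by multiplying one of the spaces by a nonzero rational section.
- **(Z2)** If $U'\subset U$, then $0\le\zeta(U;V,W)-\zeta(U';V,W)\le\dim U/U'$.
- **(Z3)** If $V'\subset V$, then $\zeta(U;V,W)\le\zeta(U;V',W)$.
- **(Z4)** If $U=\bigoplus U_i$ and the sum $\sum U_iV$ is direct, then $\zeta(U;V)=\sum\zeta(U_i;V)$.
- **(Z5)** It is upper semicontinuous as $U,V,W$ vary in Grassmannians.

For (Z3), write $V=V'\oplus V''$. The component of a cycle of highest degree in $V''$ lies in $Z(U;V',W)\otimes\bigwedge V''$. The other properties are immediate.

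Put $\varphi(j,k)=\mathbb E\,(j-\mathrm{Bin}(k,\tfrac12))_+$. Then $\varphi(g,2g)\le\sqrt g$, and Hoeffding's inequality gives
$$\varphi(j,k)\le j\exp\big(-2(k/2-j)^2/k\big)\qquad(j\le k/2).$$

For points $x_1,\dots,x_k$ and $J\subset[k]$, let $U(-x_J)$ be the subspace of $U$ vanishing at all $x_i$ with $i\in J$. The next lemma refines the argument behind Green's vanishing theorem [Gr] and the technique of projecting syzygies.

**Lemma 1.** *Let $j\le k\le\dim V$.*

*(a) If $x_1,\dots,x_k$ impose independent conditions on $V$, then*
$$\zeta(U;V,W)\le2^{-k}\sum_{J\subset[k]}\zeta\big(U(-x_J);V(-x_{[k]}),W\big).$$

*(b) For general points,*
$$\zeta(U;V,W)\le\zeta\big(U(-x_{[j]});V(-x_{[k]}),W\big)+\varphi(j,k).$$
*The same holds with the pair $(U(-x_{[j]}),V(-x_{[k]}))$ replaced by any limit of such pairs.*

*(c) $\zeta(U;V)\le\varphi(\dim U,\dim V)$.*

*Proof.* For (a) it suffices, by iteration, to treat one point $x$. Let $\iota$ be contraction with evaluation at $x$, a nonzero functional on $V$. It anticommutes with the differentials, so it acts on $Z(U;V,W)$. Its kernel there is $Z(U;V(-x),W)$. Evaluating the coefficients of $\partial_V\Psi=0$ at $x$ shows that $\iota\Psi$ has coefficients in $U(-x)$. So the image lies in $Z(U(-x);V(-x),W)$. This proves (a).

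For general points, the term indexed by $J$ depends only on $|J|$. By (Z2) it exceeds the term indexed by $[j]$ by at most $(j-|J|)_+$. Together with (Z5), this gives (b).

For (c), apply (a) to $\dim V$ general points. ∎

**Lemma 2 (peeling).** *Let $C=\{f=0\}$ be a prime divisor on a smooth $Y$. Put $U^-=\{u/f: u\in U,\ u|_C=0\}$, and define $V^-$ likewise. Then*
$$\zeta(U;V)\le\zeta(U^-;V^-)+\zeta\big(U|_C;\,V|_C,\,V^-|_C\big).$$

*Proof.* Choose splittings $U=U_1\oplus fU^-$ and $V=V_1\oplus fV^-$, and write $\partial_V=\partial_1+\partial^-$ accordingly. Write a cycle as $\sum_i(\alpha_i+\gamma_i)$. Here $i$ is the exterior degree in $V_1$, and $\alpha_i$ and $\gamma_i$ have coefficients in $U_1$ and $fU^-$ respectively. The cycle equations are
$$\partial^-(\alpha_i+\gamma_i)+\partial_1(\alpha_{i+1}+\gamma_{i+1})=0.\tag{$E_i$}$$
Filter the cycles by their last nonzero component in the order $\gamma_0,\alpha_0,\gamma_1,\alpha_1,\dots$

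If this component is $\gamma_i$, then $(E_i)$ gives $\partial^-\gamma_i=0$. These graded pieces have total dimension at most $2^{\dim V}\zeta(U^-;V^-)$.

Suppose it is $\alpha_i$. Dividing $(E_i)$ by $f$ and restricting to $C$ shows that $\alpha_i$ is killed by the differential of $V^-|_C$. Restricting $(E_{i-1})$ to $C$ shows that it is killed by the differential of $V_1\cong V|_C$. Since $U_1\cong U|_C$, these pieces have total dimension at most $2^{\dim V}\zeta(U|_C;V|_C,V^-|_C)$. ∎

## 3. The projective plane

Write $S_e=H^0(\mathbb P^n,\mathcal O(e))$.

**Proposition 3.** *On $\mathbb P^2$ we have $\zeta(S_e;S_e)=O(e)$.*

*Proof.* Let $e\ge12$ and $m=\lfloor e/4\rfloor$. Let $C$ be an irreducible rational plane curve of degree $m$ with $g=\binom{m-1}2$ nodes. We show that
$$\zeta(S_e|_C;\,S_e|_C,\,S_{e-m}|_C)=O(e).\tag{2}$$
Lemma 2 then gives $\zeta(S_e;S_e)\le\zeta(S_{e-m};S_{e-m})+O(e)$, and summing a geometric series finishes the proof.

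Choose a coordinate $x$ on the normalization $\mathbb P^1$ so that the nodes have preimages $a_i,b_i\in\mathbb C$. Put $h=\prod_i(x-a_i)(x-b_i)$. For $D\ge2g$ and $c\in(\mathbb C^*)^g$ put
$$W(D,c)=\{f\in\mathbb C[x]_{\le D}: f(a_i)=c_if(b_i)\text{ for all }i\}.$$
This is a base-point-free subspace of $H^0(\mathcal O(D))$ of codimension $g$. The spaces in (2) pull back to spaces of this form, with $D=me$, $me$ and $D_2:=m(e-m)$.

For $W=W(D,c)$, write the kernel of $W\otimes\mathcal O\to\mathcal O(D)$ as $M_W=\bigoplus_l\mathcal O(-\mu_l)$. Then $\mu_l\ge1$ and $\sum\mu_l=D$.

We claim that $\mu_l\le2$. This says $H^1(M_W(1))=0$, that is, $W+xW=\mathbb C[x]_{\le D+1}$. The left side contains all multiples of $h$ of degree at most $D+1$. Modulo these, it contains the independent value vectors $(c_i,1)$ and $(c_ia_i,b_i)$ supported on any one pair $(a_i,b_i)$. The claim follows.

Apply Lemma 1(b) to $U=V=W(me,c)$ with $j=g$ and $k=2g$. Use the points $a_i+\varepsilon$, followed by the points $b_i+\varepsilon$, and let $\varepsilon\to0$. Put $D_1=me-2g$. The subspace of $U$ tends to $h\,\mathbb C[x]_{\le D_1}$. The subspace of $V$ is $h(x-\varepsilon)W(D_1,c(\varepsilon))$, where
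$$c_i(\varepsilon)=c_i\frac{h(b_i-\varepsilon)}{h(a_i-\varepsilon)}\longrightarrow c_i\frac{h'(b_i)}{h'(a_i)}\in\mathbb C^* .$$
So the left side of (2) is at most $\sqrt g+\zeta(\mathbb C[x]_{\le D_1};W_1,W_2)$, where $W_i$ has the form $W(D_i,\cdot)$.

The cycle space in the last term is $H^0(\bigwedge M_{W_1}\otimes\bigwedge M_{W_2}\otimes\mathcal O(D_1))$. That term therefore equals
$$\tfrac14\,\mathbb E\Big(D_1+1-\sum_l\xi_l\mu_l\Big)_+ ,$$
where the $\mu_l$ run over both bundles and the $\xi_l$ are independent and uniform in $\{0,1\}$. The variable in parentheses has mean $1+(D_1-D_2)/2=3m/2$. Its variance is $\frac14\sum\mu_l^2\le(D_1+D_2)/2\le me$. This proves (2). ∎

## 4. Projective spaces of dimension at least three

We identify a finite set of exponents with the span of its monomials. Put $\Delta^m(e)=\{a\in\mathbb N^m:|a|\le e\}$, so that $S_e=\Delta^n(e)$. A *staircase* is a subset closed under decreasing coordinates.

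We use Hartshorne's distractions [Ha]. If $G\subset\Delta^m(e)$ is a staircase, the points $\varepsilon G\subset\mathbb C^m$ impose independent conditions on $\Delta^m(e)$. The subspace vanishing on them tends to $\Delta^m(e)\setminus G$ as $\varepsilon\to0$. Both facts follow from the basis
$$\prod_i\prod_{0\le\nu<a_i}(x_i-\nu\varepsilon),\qquad a\in\Delta^m(e),$$
whose member indexed by $a$ is nonzero at $\varepsilon g$ exactly when $g\ge a$.

The same construction works in the affine chart at any vertex of the simplex. It also works for two disjoint staircases at different vertices, because the two limit subspaces are then transverse.

**Lemma 4.** *Let $m\ge2$. There are $\delta,c>0$ such that, for large $e$ and all $e_1,e_2\ge(1-\delta)e$,*
$$\zeta\big(\Delta^m(e);\Delta^m(e_1),\Delta^m(e_2)\big)\le\exp(-ce^m).$$

*Proof.* Drop the superscript $m$. By (Z3) we may assume $e_1=e_2=e':=\lceil(1-\delta)e\rceil$. Put
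$$\sigma=\lfloor e/10\rfloor,\quad\tau=\lfloor3^{1/m}\sigma\rfloor,\quad s=|\Delta(\sigma)|,\quad w=|\Delta(e')|.$$
Then $|\Delta(\tau)|=(3+o(1))s$. Choose $\delta<1/2$ so that $|\Delta(e)|-w\le s/4$ for large $e$. Put
$$U'=x_1^{e-\sigma}\Delta(\sigma)\oplus x_2^{e-\sigma}\Delta(\sigma),\qquad V'=x_1^{e'-\tau}\Delta(\tau).$$
The sets $G=\Delta(e)\setminus U'$ and $H=\Delta(e')\setminus V'$ are staircases. Put $g=\lfloor w/2-s/10\rfloor$ and $j=|G|-g$. Then
$$0\le j\le w/2-1.65s+1,\qquad |H|/2=w/2-(1.5+o(1))s,\qquad |G\cap H|\ge|H|-2s\ge j .$$

Apply Lemma 1(b) to the third space with parameters $(g,w)$. This removes that space and imposes $g$ general points on the first. Apply it again to the second space with parameters $(j,|H|)$.

Specialize the latter $|H|$ points to $\varepsilon H$, with the first $j$ in $\varepsilon(G\cap H)$. Specialize the earlier $g$ points to the remaining points of $\varepsilon G$. Letting $\varepsilon\to0$ bounds our quantity by
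$$\varphi(g,w)+\varphi(j,|H|)+\zeta(U';V').$$
The products of $V'$ with the two summands of $U'$ have $x_2$-degrees at most $3\sigma$ and at least $9\sigma$, respectively. So (Z4) and Lemma 1(c) give $\zeta(U';V')\le2\varphi(s,|\Delta(\tau)|)$. Since $s\asymp e^m$, Hoeffding's inequality gives the required bound for all three terms. ∎

From now on $n\ge3$. The next lemma treats the small piece that we will isolate. The term $1$ in it accounts for the trivial cycles $\bigwedge^{p+1}T\subset T\otimes\bigwedge^pT$.

**Lemma 5.** *Put $K'=n2^{n+1}$ and $K=3K'$. Let*
$$T=\bigoplus_{i=1}^Kt_i\Delta^n(w)=H^0(\mathbb P^n\times\mathbb P^{K-1},\mathcal O(w,1)).$$
*Then $\zeta(T;T)\le1+\exp(-cw^{n-1})$ for some $c>0$ and all large $w$.*

*Proof.* In this proof, *negligible* means at most $\exp(-cw^{n-1})$ for some $c>0$. Let $F_k\subset\Delta^n(w)$ consist of the polynomials not involving $x_k$, and put $f=\dim F_k\asymp w^{n-1}$. Give each $i\le K'$ a *type* $k(i)\in[n]$, using each type $2^{n+1}$ times. Put $V=\bigoplus_{i\le K'}t_iF_{k(i)}$.

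*Step 1: reduction to $V$.* A point lying over the $i$-th coordinate point $o_i\in\mathbb P^{K-1}$ imposes a condition only on the $i$-th summand of $T$. For $i\le K'$, the monomials outside $F_{k(i)}$ form a staircase at the vertex $x_{k(i)}^w$. Place the corresponding points over $o_i$, and list all these points first. For $i>K'$, place $|\Delta^n(w)|$ general points over $o_i$.

The first group contains at most a third of the points. So Lemma 1(b) and (Z4) give, up to a negligible error,
$$\zeta(T;T)\le\zeta\Big(V\oplus\bigoplus_{i>K'}t_i\Delta^n(w);\,V\Big)=\zeta(V;V)+2K'\,\zeta(\Delta^n(w);V).$$
In the last term, keep only the summands of $V$ of type 1, by (Z3), and split $\Delta^n(w)$ by degree in $x_1$. Lemma 1(c) gives $\zeta(\Delta^n(w);V)\le(w+1)\varphi(f,2^{n+1}f)$, which is negligible.

*Step 2: cycles on $V$.* The space $Z(V;V)$ is multigraded by degree in the $t_i$. Call a multidegree *good* if the variables of each type have total degree at least $2^{n-1}f+2$. Each type supplies $2^{n+1}f$ basis vectors of $V$. By Hoeffding's inequality, the other multidegrees contribute negligibly to $\zeta(V;V)$. It therefore suffices to show that every cycle $\Psi\in V\otimes\bigwedge^pV$ of good multidegree lies in $\bigwedge^{p+1}V$.

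View $\Psi$ as a function $\Psi(z_0;z_1,\dots,z_p)$, alternating in $z_1,\dots,z_p$. Put
$$\Psi_\alpha=(-1)^\alpha\Psi(z_\alpha;z_0,\dots,\widehat{z_\alpha},\dots,z_p).$$
We must show that all the $\Psi_\alpha$ are equal. By linearity in $t$, we may take $z_\alpha=(\xi_\alpha,o_{i_\alpha})$ with $\xi_\alpha\in\mathbb C^n$, where the indices $i_\alpha$ realize the given multidegree. Say that $\alpha$ has type $k(i_\alpha)$.

Each $\Psi_\alpha$ has degree at most $w$ in each $\xi_\gamma$. It does not depend on the $k$-th coordinate of $\xi_\gamma$ when $\gamma$ has type $k$. Moreover,
$$\Psi_\alpha-\Psi_\beta=\pm\big(\Psi(z_\alpha;z_\beta,\dots)+\Psi(z_\beta;z_\alpha,\dots)\big).$$
The coefficient of $t_{i_\alpha}t_{i_\beta}$ in the equation $\partial\Psi=0$ shows that this vanishes when $\xi_\alpha=\xi_\beta$. That is the case $k=0$ of the following statement.

> $(C_k)$ For all $\alpha,\beta$, we have $\Psi_\alpha=\Psi_\beta$ whenever $\xi_\alpha$ and $\xi_\beta$ agree in all coordinates after the $k$-th.

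Assume $(C_{k-1})$, and restrict to the locus where $\xi_\alpha,\xi_\beta$ agree after the $k$-th coordinate. Let $\gamma\ne\alpha,\beta$ have type $k$, and suppose that $\xi_\gamma$ agrees with $\xi_\alpha$ outside coordinate $k$.

We may change the $k$-th coordinate of $\xi_\gamma$ without changing any of the functions. Setting it equal to that of $\xi_\alpha$ gives $\Psi_\alpha=\Psi_\gamma$. Setting it equal to that of $\xi_\beta$ gives $\Psi_\gamma=\Psi_\beta$, by $(C_{k-1})$. So $\Psi_\alpha=\Psi_\beta$ at such configurations.

On our locus, regard $\Psi_\alpha-\Psi_\beta$ as a polynomial in the $n-1$ coordinates of $\xi_\alpha$ other than the $k$-th, with all remaining free coordinates fixed and general. It has degree at most $2w$. We have just shown that it vanishes at one general point for each $\gamma\neq\alpha,\beta$ of type $k$. There are at least $2^{n-1}f\ge\binom{2w+n-1}{n-1}$ such points, so the polynomial is zero.

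This proves $(C_k)$ for all $k$, and $(C_n)$ is the desired conclusion. ∎

**Proposition 6.** *For $n\ge3$ and fixed $b\in\mathbb Z$, there is $c>0$ such that, for large $e$,*
$$\zeta(S_{e+b};S_e)\le\dim S_b+\exp(-ce^{n-1}).$$

*Proof.* Now *negligible* means at most $\exp(-ce^{n-1})$.

*The case $b=0$.* Write exponents as $(y,u)\in\mathbb N^{n-1}\times\mathbb N$. Take $\delta$ from Lemma 4 with $m=n-1$. Fix a sufficiently small $\eta>0$ and put
$$l=\lfloor\eta e\rfloor,\quad a=\lfloor\delta l/2\rfloor,\quad h=\lfloor\eta^2e\rfloor,\quad w=\lfloor\eta^3e\rfloor .$$
For $1\le i\le K$ let
$$\Sigma_i=(a+4^iw,\ e-w-a-4^iw,\ 0,\dots,0)+\Delta^n(w),\qquad\Sigma=\bigcup_i\Sigma_i .$$
The set $\Sigma$ is closed upwards in $\Delta^n(e)$ and lies in $\{y_1\ge a,\ u\le w\}$. The sets $\Sigma_i+\Sigma_j$ for $i\le j$ are pairwise disjoint, as their first coordinates show. Hence $\zeta(\Sigma;\Sigma)=\zeta(T;T)$, with $T$ as in Lemma 5.

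Inside $\Delta^n(e)$ consider
$$G=\{u<h\}\setminus\Sigma,\qquad H=G\cup\{u\le e-l,\ y_1<a\},\qquad G_\infty=\{u>e-l\}.$$
Here $G\subset H$ are staircases at the origin, and $G_\infty$ is a staircase at the vertex $u=e$, disjoint from $H$. With constants depending only on $n$,
$$|G|+|G_\infty|\le C\eta^2e^n,\qquad |H|\ge c\,\delta\eta\, e^n .$$
So $|G\cup G_\infty|\le\frac13|H\cup G_\infty|$ if $\eta$ is small. By Lemma 1(b), up to a negligible error, $\zeta(S_e;S_e)\le\zeta(U;V)$, where
$$U=\Sigma\cup\{h\le u\le e-l\},\qquad V=\Sigma\cup\{h\le u\le e-l,\ y_1\ge a\}.$$

Now remove the layers $u=e-l,\dots,h+1$ from both sets, one at a time. Each removal is an application of Lemma 2 on $\mathbb A^{n-1}\times\mathbb P^1$, with $C=\mathbb A^{n-1}\times\{\infty\}$. Removing layer $u$ costs
$$\zeta\big(\Delta^{n-1}(e-u);\ \Delta^{n-1}(e-u-a),\ \Delta^{n-1}(e-u-a+1)\big).$$
Since $e-u\ge l$ and $a\le\delta l$, Lemma 4 shows that the total cost is negligible.

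What remains of $U$ is $\Sigma\cup U_h$, where $U_h$ is the layer $u=h$. What remains of $V$ contains $\Sigma$. Since $2w<h$, properties (Z3) and (Z4) bound the remaining term by
$$\zeta(\Sigma;\Sigma)+\zeta(U_h;\Sigma)\le\zeta(T;T)+\varphi(|U_h|,|\Sigma|).$$
The last term is negligible because $|U_h|=O(e^{n-1})$ and $|\Sigma|\asymp e^n$. Lemma 5 finishes this case.

*The case $b<0$.* The space $Z(S_e;S_e)$ contains the trivial cycles $\bigwedge^{\ge1}S_e$. They meet $Z(S_{e+b};S_e)$ in $\bigwedge^{\ge1}S_{e+b}$. Hence
$$\zeta(S_{e+b};S_e)\le\zeta(S_e;S_e)-1+2^{\dim S_{e+b}-\dim S_e},$$
which is negligible.

*The case $b>0$.* Peel off a hyperplane at most $b$ times. By Lemmas 2 and 4, we may then assume $e=(b+1)e'$. By (Z3), replace $S_e$ by its monomials whose exponents are all divisible by $b+1$.

Now (Z4) splits $\Delta^n(e+b)$ into residue classes $\gamma\in\{0,\dots,b\}^n$. The class $\gamma$ contributes $\zeta(S_{e'+b_\gamma};S_{e'})$, where $b_\gamma=\lfloor(b-|\gamma|)/(b+1)\rfloor\le0$. Exactly $\dim S_b$ classes have $b_\gamma=0$. The previous two cases complete the proof. ∎

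## 5. Arbitrary varieties

Let $n\ge2$ and $V=H^0(X,L)$. Call a quantity *small* if it is $O(d\,2^r)$ when $n=2$, or at most $2^{r-cd^{n-1}}$ for some $c>0$ when $n\ge3$. Quantities bounded by a polynomial in $d$ are small.

For a vector bundle $G$, let $K_{p,1}(G)$ be the Koszul homology at $H^0(G\otimes L)\otimes\bigwedge^pV$. We use Green's vanishing theorem [Gr, Theorem 3.a.1]: for any linear series $W$, the Koszul differential is injective on $H^0(G)\otimes\bigwedge^pW$ when $p\ge h^0(G)$.

**Proposition 7.** *For every fixed line bundle $B$ on $X$, the sum $\sum_p\dim K_{p,1}(B)$ is small.*

*Proof.* Choose a finite map $\pi:X\to\mathbb P^n$ defined by a multiple of $A$. Write $L=\pi^*\mathcal O(e)\otimes Q$, where $e\asymp d$ and $Q$ belongs to a fixed finite set of very ample bundles. We may treat each $Q$ separately. Choose $s\in H^0(Q)$ with smooth irreducible divisor $D$, so that $sS_e\subset V$.

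The sheaf $F=\pi_*(B\otimes Q)$ is locally free. Dualizing a presentation of $F^*$ gives an exact sequence $0\to F\to F_0\to F_1$, with $F_0,F_1$ sums of line bundles. Let $\partial_0$ be the Koszul differential of $S_e$. Let $Z(F)$ be its kernel on $H^0(F(e))\otimes\bigwedge S_e$, and define $Z(F_0)$ likewise. Note that $H^0(F(e))=H^0(B\otimes L)$ and $Z(F)\subset Z(F_0)$.

If $n=2$, then (Z2), (Z3) and Proposition 3 give $\zeta(H^0(B\otimes L);V)=O(d)$, as required.

Let $n\ge3$. Consider the map
$$Z(F)\big/\partial_0\big(H^0(F)\otimes\textstyle\bigwedge S_e\big)\longrightarrow Z(F_0)\big/\partial_0\big(H^0(F_0)\otimes\bigwedge S_e\big).\tag{3}$$
It is injective in exterior degrees at least $h^0(F_1)$. Indeed, if $\partial_0\Theta\in Z(F)$, then the image of $\Theta$ in $H^0(F_1)\otimes\bigwedge S_e$ is a cycle, and so is zero by Green's theorem. By Proposition 6 and Green's theorem, the target of (3) has dimension at most $2^{\dim S_e}\exp(-ce^{n-1})$. The source therefore satisfies a bound of the same form.

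Write $V=sS_e\oplus V_1$ and $\partial_V=s\partial_0+\partial_1$. The component $\Psi$ of highest $V_1$-degree of a cycle in $Z(H^0(B\otimes L);V)$ satisfies
$$\partial_0\Psi=0,\qquad(\partial_1\Psi)|_D=0 .$$
By the bound on (3), a subspace of small codimension in the space of solutions consists of elements $\partial_0\Theta$ with
$$\Theta\in H\otimes\textstyle\bigwedge S_e\otimes\bigwedge V_1,\qquad H=H^0(B\otimes Q),\qquad(\partial_1\partial_0\Theta)|_D=0 .$$
The elements with $\Theta|_D=0$ form a space of dimension $h^0(B)2^{r+1}$. We claim that the possible restrictions $\Theta|_D$ form a space of small dimension.

Both $S_e|_D$ and $V_1|_D=V|_D$ have dimension at least $k=\binom{e+n-1}{n-1}$. Choose $k$ general points $x_1,\dots,x_k\in D$. Extend the evaluations at these points to bases of $S_e^*$ and $V_1^*$, and expand $\Theta|_D$ in the dual exterior bases. The equation shows that the coefficient $\Theta_{I,J}\in H|_D$ vanishes at $x_i$ for each $i\in I\cap J\cap[k]$. So this coefficient is zero if $|I\cap J\cap[k]|\ge\dim H$. The dimension in question is thus at most
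$$\dim H\cdot2^{r+1}\cdot\Pr\big(\mathrm{Bin}(k,\tfrac14)<\dim H\big),$$
which is small because $\dim H$ is constant.

Hence $\dim Z(H^0(B\otimes L);V)$ exceeds $h^0(B)2^{r+1}$ by at most a small amount. By Green's theorem, the boundaries have dimension $h^0(B)2^{r+1}$ minus a polynomially bounded amount. ∎

We can now treat the first and the $n$-th row together.

**Proposition 8.** *Let $u_p$ be either $k_{p,1}$ or $k_{r-n-p,\,n}$. Then $\sum_pu_p$ is small. Moreover, there are an integer $h$ independent of $d$ and simplicial complexes $\Gamma_1,\dots,\Gamma_N$ on $r+1$ vertices such that*
$$u_{h+i}=\sum_\nu f_i(\Gamma_\nu)\qquad(i\ge0),$$
*where $f_i$ counts faces with $i$ elements.*

*Proof.* Let $M=\ker(V\otimes\mathcal O_X\to L)$. We use the exact sequences
$$0\to\textstyle\bigwedge^{p+1}M\to\bigwedge^{p+1}V\otimes\mathcal O_X\to\bigwedge^pM\otimes L\to0 .$$
Contraction by $V^*$ acts on them, compatibly up to sign. These sequences, Serre vanishing and Serre duality give
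$$K_{r-n-p,n}(X;L)\cong H^{n-1}\big(\textstyle\bigwedge^{r-p-1}M\otimes L\big)\cong H^1\big(\bigwedge^{p+1}M\otimes\omega_X\big)^* .$$

Fix an exact sequence of vector bundles $0\to\omega_X\to G\to G'\to0$, where $G$ is a sum of line bundles and $H^1(G)=0$. By Green's theorem, $H^0(\bigwedge^{p+1}M\otimes G')=0$ for $p\ge h^0(G')$. For such $p$,
$$H^1\big(\textstyle\bigwedge^{p+1}M\otimes\omega_X\big)\subset H^1\big(\bigwedge^{p+1}M\otimes G\big)=K_{p,1}(G).$$
For the first row, take $G=\mathcal O_X$ instead.

In both cases there is a constant $h\ge\max(1,h^0(G))$ with the following property. For $p\ge h$, the number $u_p$ is the dimension of a subspace $Y_p\subset K_{p,1}(G)$, and contraction maps $Y_{p+1}$ into $Y_p$. The terms $u_p$ with $p<h$ have polynomially bounded sum, by the size of the Koszul complex. So Proposition 7 shows that $\sum u_p$ is small.

Let $J$ be the $h$-th syzygy module of $\bigoplus_{q\ge0}H^0(G\otimes L^q)$ over $\operatorname{Sym}V$. By Green's theorem, $J$ vanishes in degrees at most $h$. The connecting maps in Koszul homology therefore identify $K_{h+i,1}(G)$ with
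$$\ker\big(J_{h+1}\otimes\textstyle\bigwedge^iV\to J_{h+2}\otimes\bigwedge^{i-1}V\big),$$
and they commute with contraction up to sign.

Thus $\bigoplus_iY_{h+i}^*$ is a graded quotient of the free $\bigwedge V^*$-module $J_{h+1}^*\otimes\bigwedge V^*$. Replace the submodule of relations by its initial submodule, as in [AHH]. This preserves the Hilbert function, and the quotient becomes a direct sum of exterior face rings of simplicial complexes. ∎

## 6. Proofs of the theorems

For $d\gg0$, the groups $K_{p,q}$ with $q\notin[1,n]$ vanish unless $p=0$ or $p\ge r-O(1)$ [EL1, §5]. We also have
$$\sum_{p,q}(-1)^pk_{p,q}T^{p+q}=(1-T)^{r+1}\sum_{q\ge0}h^0(L^q)T^q=(1-T)^{r-n}\theta(T),\tag{4}$$
where $\theta$ is a polynomial of degree at most $n+1$. Riemann–Roch gives, coefficientwise,
$$\theta=r(T+T^2)+O(d)\quad(n=2),\qquad\theta=r(T+4T^2+T^3)+O(d^2)\quad(n=3).$$

**Proof of Theorem B.** For a simplicial complex on $r+1$ vertices, double counting shows that $f_i/\binom{r+1}i$ is nonincreasing in $i$. So Proposition 8 gives
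$$\frac{u_{h+i}}{\binom{r+1}i}\sum_{j\le i}\binom{r+1}j\le\sum_pu_p=O(d\,2^r).$$
For $i\ge r/2-O(1)$, the sum on the left is at least $2^{r-1}$. Hence, for $t=p/r$ in a compact subset of $(0,1)$,
$$k_{p,1}=O(d)\binom rp\ \text{ if }p\ge\frac r2-1,\qquad k_{p,2}=O(d)\binom rp\ \text{ if }p\le\frac r2+1 .$$
The coefficient of $T^{p+1}$ in (4) gives
$$k_{p,1}-k_{p-1,2}=r\left[\binom{r-2}p-\binom{r-2}{p-1}\right]+O(d)\binom rp=\binom rp\big(r(1-t)(1-2t)+O(d)\big).$$
Both formulas follow, since $d\asymp\sqrt r$ and $\binom r{p+1}=\binom rp\big(\frac{1-t}t+O(1/r)\big)$. ∎

**Proof of Theorem C.**

*Part 1.* The upper bound is Proposition 8. By the nonvanishing (1), we have $u_{h+i}\ne0$ for some $i\ge r-Cd^{n-1}$. Some $\Gamma_\nu$ then has a face with $i$ elements, and hence at least $2^i$ faces. This gives the lower bound.

*Part 2.* Write the upper bound as $\sum u_p\le2^{r-\mu}$ with $\mu=cd^{n-1}$, and put $\lambda=\lfloor\mu/5\rfloor$. Fix one $\Gamma_\nu$ and an $i\ge r/2-\lambda$ with $f_i>0$. Write $f_i=\binom xi$ with real $x\ge i$. If $x\ge2i-\lambda$, then
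$$f_i\ge\binom{2i-\lambda}{i-\lambda}\ge\binom{2i-2\lambda}{i-\lambda}\ge\frac{2^{r-4\lambda}}{2r+3}>2^{r-\mu},$$
which is impossible. So $x<2i-\lambda$.

Lovász's form of the Kruskal–Katona theorem [Lo, Problem 13.31] states that $f_{i-1}\ge\binom x{i-1}$. Therefore
$$\frac{f_i}{f_{i-1}}\le\frac{x-i+1}i\le1-\frac{\lambda-1}{r+1}\le1-\frac{c'}d .$$
Summing over $\nu$ gives $u_{h+i}\le(1-c'/d)u_{h+i-1}$ for all $i\ge r/2-\lambda$. After decreasing the constant, this gives both inequalities.

*Part 3.* By part 1, rows 1 and 3 contribute $o\big(\binom rp\big)$ to the coefficient of $T^{p+2}$ in (4). So
$$k_{p,2}=r\left[4\binom{r-3}p-\binom{r-3}{p+1}-\binom{r-3}{p-1}\right]+O(d^2)\binom rp=(1+o(1))\frac r4\binom rp.\qquad∎$$

**Proof of Theorem A.** Put $p(a)=\lfloor(r+a\sqrt r)/2\rfloor$. By the de Moivre–Laplace theorem, $\binom r{p_d}/\binom r{p(0)}\to\exp(-a^2/2)$ whenever $(2p_d-r)/\sqrt r\to a$. Together with Theorem C(3), this proves the conjecture for $n=3$, $q=2$.

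Let $n=2$, and put $\rho_d(a)=k_{p(a),q}\big/\big(\sqrt r\binom r{p(a)}\big)$. The conjecture for row $q$ would give $\rho_d(a)/\rho_d(0)\to1$ for every $a$. Take $a<0$ if $q=1$, and $a>0$ if $q=2$. Theorem B gives a constant $C$, independent of $a$, such that
$$\limsup_d\rho_d(0)\le C,\qquad\liminf_d\rho_d(a)\ge|a|/2-C .$$
This is a contradiction for $|a|>4C$.

Let $n\ge3$. By Theorem C(2), the ratios $k_{p(1),1}/k_{p(0),1}$ and $k_{p(-1),n}/k_{p(0),n}$ are at most $(1-c/d)^{\sqrt r/2-1}$. This tends to $0$, because $\sqrt r/d\asymp d^{n/2-1}\to\infty$. The conjecture predicts the limit $\exp(-1/2)$ for both ratios. ∎
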